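\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\W{\mathbb{W}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\cS{\mathcal{S}}
\def\cR{\mathcal{R}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\e{\varepsilon}
\def\1{\mathbf{1}}

\title{Sharp integrability of the Brownian density\\ of the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The density of the KPZ fixed point at time $t$ with respect to Brownian motion on a compact interval is bounded if the initial condition satisfies $\limsup_{|x|\to\infty} t h_0(x)/x^2<3/4$, and unbounded if this limit superior exceeds $3/4$. For every initial condition with a finite solution, we also find the critical exponent for the density to be in $L^p$. In particular, the Airy$_1$ process has a bounded density. Hammond's $L^p$ conjecture holds, in a stronger form, for initial conditions of at most linear growth, but it fails for some that grow faster.
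\end{abstract}

\section{Introduction}

The growth models in the universality class of Kardar, Parisi and Zhang \cite{KPZ} are expected to share a single scaling limit. Its most complete description is the directed landscape $\cL(x,s;y,t)$, $s<t$, of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. This random continuous function obeys the metric composition law
\[\cL(x,r;y,t)=\max_{z}\big(\cL(x,r;z,s)+\cL(z,s;y,t)\big),\qquad r<s<t.\]
Its increments over disjoint time intervals are independent, and the increment over an interval of length $s$ has the law of $s^{1/3}\cS(s^{-2/3}x,s^{-2/3}y)$. Here $\cS(x,y)=\cL(x,0;y,1)$ is the Airy sheet, and $\A_1=\cS(0,\cdot)$ is the parabolic Airy$_2$ process.

The height function of a growth model has as its limit the KPZ fixed point of Matetski, Quastel and Remenik \cite{MQR}. By Nica, Quastel and Remenik \cite{NQR}, the fixed point with initial condition $h_0:\R\to\R\cup\{-\infty\}$ is given by
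\[h_t(y)=\sup_{x\in\R}\big(h_0(x)+\cL(x,0;y,t)\big).\]
The choice $h_0\equiv0$ gives the Airy$_1$ process. Sarkar and Vir\'ag \cite[Proposition 6.1]{SV} showed that $h_t$ is finite everywhere exactly for the following initial conditions, and that the supremum can then be restricted, locally in $y$, to a random compact set.

\begin{definition}
An initial condition $h_0\not\equiv-\infty$ is {\bf $t$-finitary} if it is locally bounded above and $(x^2/t-h_0(x))/|x|\to\infty$ as $|x|\to\infty$.
\end{definition}

Fix $I=[a,b]$ with $\ell=b-a>0$. Let $\C(I)$ be the space of continuous functions on $I$, and $\C_0(I)$ the subspace of those that vanish at $a$. All Brownian motions have diffusion parameter $2$, and $\mu$ is Wiener measure on $\C_0(I)$. The main theorem of \cite{SV} says that for $t$-finitary $h_0$, the law of $h_t(\cdot)-h_t(a)$ on $I$ has a density $X$ with respect to $\mu$. We show that the size of $X$ is governed by the two numbers
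\[\beta=\limsup_{|x|\to\infty}\frac{t\,h_0(x)}{x^2}\in[-\infty,1],\qquad
\kappa=\liminf_{|x|\to\infty}\frac{x^2-t\,h_0(x)}{|x|^{4/3}}\in[0,\infty].\]
For $f\in\C(I)$ put $V(f)=f(a)+f(b)-2\min_If$. The following two theorems are our main results.

\begin{theorem}\label{t:bdd}
Let $h_0$ be $t$-finitary. There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If $\beta<3/4$, then $X(f)\le Ce^{-cV(f)^{3/2}}$ for $\mu$-a.e.\ $f$. In particular, $X\in L^\infty(\mu)$.
\item[(ii)] If $\beta>3/4$, then $X\notin L^\infty(\mu)$.
\item[(iii)] In all cases, $X(f)\ge ce^{-CV(f)^{3/2}}$ for $\mu$-a.e.\ $f$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:lp}
Let $h_0$ be $t$-finitary and set
\[p_c=1+\frac{4\kappa^{3/2}}{3\ell}\in[1,\infty].\]
Then $X\in L^p(\mu)$ for $1\le p<p_c$, and $X\notin L^p(\mu)$ for $p>p_c$. In particular, $X$ lies in $L^p(\mu)$ for all finite $p$ if and only if $\kappa=\infty$.
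\end{theorem}

\begin{remark}
Part (i) covers the Airy$_1$ process and every initial condition of at most linear growth. Its constants are uniform over all $h_0$ with $h_0(x)\le C_0+\beta_0x^2/t$ and $\sup_{[-C_0,C_0]}h_0\ge-C_0$, for fixed $t$, $I$, $C_0$ and $\beta_0<3/4$.

For $h_0(x)=x^2$ the solution blows up at time $1$, but the density ceases to be bounded at time $3/4$. For the $t$-finitary function $h_0(x)=x^2/t-|x|\log(1+|x|)$, the density is in no $L^p$ with $p>1$. We do not decide the borderline cases $\beta=3/4$ and $p=p_c\in(1,\infty)$.
\end{remark}

\subsection{A partial review of earlier work}
For the Airy$_2$ process, absolute continuity is due to Corwin and Hammond \cite{CH}. Calvert, Hammond and Hegde \cite{CHH}, building on \cite{HamMem}, proved that the density is in every $L^p$. Dauvergne \cite{Dau} proved that it is bounded and found its logarithmic asymptotics, which are of order $-V(f)^{3/2}$. All of these works use the Brownian Gibbs property of the Airy line ensemble.

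For general initial conditions of at most linear growth, Hammond \cite{Ham} cut the profile into a random number of patches, each comparable to Brownian motion; see also \cite{CHH}. His Conjecture 1.3, in the form recorded in \cite{SV}, asks for a single patch and a density in $L^p$ for all finite $p$. The single patch was obtained in \cite{SV}, with no bound on the density. The strongest later results known to us are those of Tassopoulos and Sarkar. In \cite{TS1,TS2} they show that an event of Wiener measure $\e$ has probability $O(\exp(-d\log^r(1/\e)))$ for some $d>0$ and $r\in(0,1)$, which gives no $L^p$ bound with $p>1$. In \cite{TS3} they prove that $X>0$ almost everywhere, and list the conjecture as open.

Theorem \ref{t:bdd}(i) proves the conjecture with $p=\infty$, and part (iii) is a quantitative form of the positivity in \cite{TS3}. The $L^p$ bounds were expected in \cite{SV,TS2} to hold for all finitary initial conditions. Theorem \ref{t:lp} shows that they do not, and identifies exactly when they do.

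\subsection{Organization of the paper}
Section \ref{s:prelim} collects the results that we quote. Section \ref{s:corr} proves correlation inequalities for TASEP and for the KPZ fixed point, and Section \ref{s:dens} turns them into a general upper bound on the density. Theorem \ref{t:bdd}(i) is proved in Section \ref{s:bdd}, and the positive half of Theorem \ref{t:lp} in Section \ref{s:lp}. Section \ref{s:lower} contains all the lower bounds.

\subsection{A few words about the proofs}
The upper bounds rest on a monotonicity property. For the TASEP height function $\xi_t$ on an interval, the ratio
\[\P(\xi_t=f)\big/\P(\xi_t\le f)\]
is a decreasing function of $f$ when the endpoints of $f$ are fixed. We deduce this by time reversal from a conditional correlation inequality. That inequality is a version for TASEP of those of van den Berg, H\"aggstr\"om and Kahn \cite{BHK} for percolation and the contact process, and as in their work the proof uses the four functions theorem.

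Monotonicity lets us exchange a piece of the height function with a piece of an independent Brownian path that runs below it. The density at a single path is then bounded by exponential moments of the height at two distant points. The constant $3/4$ comes from optimizing the distance to these points against the Tracy--Widom upper tail. The same correlation inequality bounds the density from below by that of a single narrow wedge, which we estimate by a form of the tangent method of \cite{GH,Dau}.

\section{Preliminaries}\label{s:prelim}

The rescaling $h_0\mapsto t^{-1/3}h_0(t^{2/3}\cdot)$, $I\mapsto t^{-2/3}I$ reduces both theorems to $t=1$, since it preserves $\beta$ and $\kappa^{3/2}/\ell$. From now on $h=h_1$, the initial condition is $1$-finitary, and $\phi(x)=x^2-h_0(x)$. Constants $c,C>0$ may change from line to line.

For a compact interval $J$, let $\W_J$ be the $\sigma$-finite law on $\C(J)$ of Brownian motion started from Lebesgue measure. If $h|_I$ has density $D$ with respect to $\W_I$, then
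\begin{equation}\label{e:XD}
X(f)=\int_\R D(f+u)\,du .
\end{equation}
For a continuous function $g$ we write
\[F_J(g)=\P(h\le g\text{ on }J).\]

\subsection{Properties of the Airy sheet}
Put $\cR(x,y)=\cS(x,y)+(x-y)^2$. We use the following standard facts.
\begin{enumerate}
\item[(S1)] The law of $\cR$ is invariant under translations of $\R^2$ and under the maps $(x,y)\mapsto(y,x)$ and $(x,y)\mapsto(-x,-y)$ \cite{DOV,DV}.
\item[(S2)] $\cS(x,y)+\cS(x',y')\ge \cS(x,y')+\cS(x',y)$ for $x\le x'$ and $y\le y'$ \cite{DOV}.
\item[(S3)] Events of the form $\{\cS\le g\text{ on a given set}\}$ are positively correlated. This is the Harris inequality for exponential last passage percolation, passed to the limit by \cite{DV}.
\item[(S4)] $\cS(0,0)$ and $2^{2/3}\max_y\cS(0,y)$ have the GUE and GOE Tracy--Widom laws \cite{Joh}. Hence \cite{RRV}, as $r\to\infty$,
\begin{gather*}
\P(\cS(0,0)>r)=e^{-(4/3+o(1))r^{3/2}},\qquad \P(\cS(0,0)\le-r)=e^{-(1/12+o(1))r^3},\\
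\P(\max_y\cS(0,y)\le -r)=e^{-(1/6+o(1))r^3}.
\end{gather*}
\item[(S5)] The increments of $\A_1$ on $[0,1]$ have a bounded density with respect to Wiener measure \cite{Dau}. By (S1) and chaining, the oscillation of $\cR$ on a unit square exceeds $r$ with probability at most $Ce^{-cr^2}$.
\end{enumerate}

\begin{lemma}\label{l:box}
Let $Q$ be a unit square with sides parallel to the axes. For $\e>0$ and $r\ge1$,
\begin{gather*}
\P(\max_Q\cR>r)\le C_\e e^{-(4/3-\e)r^{3/2}},\qquad \P(\min_Q\cR<-r)\le Ce^{-cr^2},\\
\P(\max_Q\cR\le-r)\ge e^{-Cr^3}.
\end{gather*}
\end{lemma}
\begin{proof}
The first two bounds follow from (S4) and (S5). For the third, take $Q=[0,1]\times[-1,0]$. On $Q$ we have $\cS(x,y)\le \cS(x,0)+\cS(0,y)-\cS(0,0)$ by (S2). By (S3) and (S4), both $\max_x\cS(x,0)$ and $\max_y\cS(0,y)$ are at most $-r$ with probability at least $e^{-(1/3+o(1))r^3}$. The event $\cS(0,0)\le-7r/4$ has much smaller probability, as $(7/4)^3/12>1/3$. So $\max_Q\cR\le 4-r/4$ with probability at least $e^{-(1/3+o(1))r^3}$.
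\end{proof}

\subsection{Brownian Gibbs property}
The process $\A_1$ is the top curve of the parabolic Airy line ensemble $\A_1>\A_2>\cdots$. Given $\A_2,\A_3,\ldots$ and the values of $\A_1$ outside an open interval, $\A_1$ on that interval is a Brownian bridge conditioned to stay above $\A_2$ \cite{CH}. We need this only in Section \ref{s:lower}.

\subsection{Large deviations of the directed landscape}\label{s:ldp}
Das, Dauvergne and Vir\'ag \cite[Theorem 1.1 and Section 1.1]{DDV} proved that, as $\lambda\to\infty$, the functions
\[\cL^\lambda(x,s;y,t)=\lambda^{-2}\cL(\lambda x,s;\lambda y,t)\]
satisfy a large deviation principle for uniform convergence on bounded sets, with speed $\lambda^3$ and a good rate function $\mathcal I$. Every $e$ with $\mathcal I(e)<\infty$ has the form
\begin{equation}\label{e:planted}
e(x,s;y,t)=\sup_\pi\Big(\nu(\operatorname{graph}\pi)-\int_s^t\pi'^2\Big),\qquad\text{with}\quad \mathcal I(e)=\frac43\int\sqrt\rho\,d\nu .
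\end{equation}
The supremum is over $H^1$ paths from $(x,s)$ to $(y,t)$. The measure $\nu$ on space-time is carried by the graphs of countably many $H^1$ paths, and $\rho$ is its density with respect to time along these graphs.

\subsection{TASEP on a ring}\label{s:tasep}
Let $N\ge4$ be even. Let $\Omega$ be the set of $N$-periodic functions $\xi:\Z\to\Z$ with steps $\pm1$ and $\xi(0)$ even. It is closed under the pointwise operations $\wedge$ and $\vee$. For $i\in\Z/N\Z$, let $T_i\xi$ agree with $\xi$ away from $i$ and satisfy
\[(T_i\xi)(i)=\max\{\xi(i-1),\xi(i+1)\}-1.\]
Thus $T_i$ preserves order, lowers $\xi(i)$ by $2$ if $i$ is a local maximum, and does nothing otherwise. TASEP is the Markov chain $\xi_t$ that applies each $T_i$ at rate one. Write $\P_\eta$ for its law started from $\eta$.

There is a sequence of such chains for which
\begin{equation}\label{e:scale}
y\mapsto \e^{1/2}\big(\xi_{2\e^{-3/2}}(2y/\e)+\e^{-3/2}\big)
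\end{equation}
converges in law to $h$, uniformly on compact sets, as $\e\to0$. Indeed, suppose first that $h_0$ is finite at only finitely many points. Then TASEP on $\Z$, started from the corresponding maximum of wedges $c_j-|\cdot-i_j|$, converges to $h$ by \cite{MQR,NQR}; tightness in the uniform topology is \cite[Theorem 4.13]{MQR}. By finite speed of propagation, we may replace this initial state by the maximum of its translates by multiples of a large $N=N(\e)$. For general $h_0$, take a sequence $x_j$ such that the points $(x_j,h_0(x_j))$ are dense in the finite part of the graph of $h_0$. The solutions started from the restrictions of $h_0$ to $\{x_1,\ldots,x_n\}$ increase to $h$, uniformly on compact sets by Dini's theorem. A diagonal argument gives the claim.

Under the scaling in \eqref{e:scale}, suitably normalized counting measure on paths with steps $\pm1$ converges to $\W_J$, by Donsker's theorem.

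\section{Correlation inequalities for the KPZ fixed point}\label{s:corr}

We begin with two exact inequalities for TASEP.

\begin{lemma}\label{l:bhk}
Let $\eta_1,\eta_2\in\Omega$, let $g_1,g_2:\Z\to(-\infty,\infty]$, and let $U\subset\Omega$ be an increasing set. Then
\[\P_{\eta_1}(\xi_t\in U,\ \xi_t\le g_1)\,\P_{\eta_2}(\xi_t\le g_2)\le
\P_{\eta_1\wedge\eta_2}(\xi_t\le g_1\wedge g_2)\,\P_{\eta_1\vee\eta_2}(\xi_t\in U,\ \xi_t\le g_1\vee g_2).\]
\end{lemma}
\begin{proof}
Call four bounded functions $G_1,\ldots,G_4\ge0$ on $\Omega$ \emph{good} if $G_3$ is nonincreasing and
\[G_1(\xi)G_2(\zeta)\le G_3(\xi\wedge\zeta)G_4(\xi\vee\zeta)\qquad\text{for all }\xi,\zeta.\]
The indicators of the four events in the statement are good, so we must show that the semigroup preserves goodness. The generator is a finite sum of bounded operators. By the Lie product formula, it suffices to treat the map $G\mapsto w_0G+w_1G\circ T$, where $T=T_i$ and $w_0,w_1\ge0$. This map keeps $G_3$ nonincreasing. Let $j,k$ range over $\{0,1\}$.

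Suppose that $\xi(i)<\zeta(i)$. By parity $\xi(i)\le\zeta(i)-2$, so $\xi(i\pm1)\le\zeta(i\pm1)$. Hence
\[T^j\xi\wedge T^k\zeta=T^j(\xi\wedge\zeta),\qquad T^j\xi\vee T^k\zeta=T^k(\xi\vee\zeta).\]
Apply goodness to the pair $(T^j\xi,T^k\zeta)$, multiply by $w_jw_k$ and sum. The case $\xi(i)>\zeta(i)$ is the same, with $j$ and $k$ exchanged on the right.

If $\xi(i)=\zeta(i)$, then
\[T^j\xi\wedge T^k\zeta\ge T^{j\vee k}(\xi\wedge\zeta),\qquad T^j\xi\vee T^k\zeta=T^{j\wedge k}(\xi\vee\zeta).\]
Since $G_3$ is nonincreasing,
\[w_jG_1(T^j\xi)\cdot w_kG_2(T^k\zeta)\le w_{j\vee k}G_3(T^{j\vee k}(\xi\wedge\zeta))\cdot w_{j\wedge k}G_4(T^{j\wedge k}(\xi\vee\zeta)).\]
The four functions theorem \cite{AD} on the lattice $\{0,1\}$ gives the required inequality for the sums.
\end{proof}

\begin{lemma}\label{l:mono}
Let $J\subset W$ be integer intervals shorter than $N$. Let $\xi'\le\xi$ be restrictions to $W$ of elements of $\Omega$, which agree outside $J$ and at the endpoints of $J$. Then for every $\eta\in\Omega$,
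\[\P_\eta(\xi_t|_W=\xi)\,\P_\eta(\xi_t\le\xi'\text{ on }J)\le \P_\eta(\xi_t|_W=\xi')\,\P_\eta(\xi_t\le\xi\text{ on }J).\]
\end{lemma}
\begin{proof}
For $\omega\in\Omega$ we have two forms of time reversal:
\begin{equation}\label{e:rev}
\P_\eta(\xi_t=\omega)=\P_{-\omega}(\xi_t=-\eta),\qquad \P_\eta(\xi_t\le\omega)=\P_{-\omega}(\xi_t\le-\eta).
\end{equation}
For the first, note that the jumps $\eta\to\omega$ and $-\omega\to-\eta$ have the same rate. The holding rates at $\omega$ and $-\omega$ also agree, because on a ring local maxima and local minima are equal in number. For the second, each of $T_i\eta\le\omega$ and $T_i(-\omega)\le-\eta$ is equivalent to $\eta\le\omega$ away from $i$. Apply this to the clock rings one at a time, and note that reversing their order preserves their law.

Now use Lemma \ref{l:bhk} with $\eta_1=-\omega$, $\eta_2=-\zeta$, $g_1=g_2=-\eta$ and $U=\{\,\cdot\ge-\eta\}$. By \eqref{e:rev}, for all $\omega,\zeta\in\Omega$,
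\begin{equation}\label{e:lattice}
\P_\eta(\xi_t=\omega)\,\P_\eta(\xi_t\le\zeta)\le\P_\eta(\xi_t=\omega\wedge\zeta)\,\P_\eta(\xi_t\le\omega\vee\zeta).
\end{equation}
Let $\zeta$ be the largest element of $\Omega$ that is at most $\xi'$ on $J$. Then $\xi_t\le\zeta$ if and only if $\xi_t\le\xi'$ on $J$. Let $\omega$ be any extension of $\xi$, and let $\omega'$ be obtained from it by substituting $\xi'$ on $J$. Since $\omega'\le\zeta$, we have $\omega\wedge\zeta=\omega'$, and $\omega\vee\zeta=\xi$ on $J$. Sum \eqref{e:lattice} over the extensions $\omega$.
\end{proof}

Next we pass to the limit.

\begin{proposition}\label{p:corr}
Let $g$ be continuous and let $J,J_1,J_2$ be compact intervals containing $a$.
\begin{enumerate}
\item[(i)] Let $U=\{h(y_1)>u_1,\ h(y_2)>u_2\}$ with $u_i\in[-\infty,\infty)$. For $w\in[g(a),\infty]$,
\[\P(U,\ h\le g\text{ on }J)\,\P(h(a)\le w)\le F_J(g)\,\P(U,\ h(a)\le w).\]
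\item[(ii)] $F_{J_1}(g)F_{J_2}(g)\le F_{J_1\cup J_2}(g)F_{J_1\cap J_2}(g)$.
\item[(iii)] The function $u\mapsto\log F_J(g+u)$ is concave on any open interval where it is finite.
\item[(iv)] Suppose that $h_0(x)>-\infty$ and $\P(h<M\text{ on }I)\ge1/2$. Put $h^x=h_0(x)+\cS(x,\cdot)$. For every Borel set $\B\subset\{f\in\C(I):f>M\}$,
\[\P(h|_I\in\B)\ge\tfrac12\P(h^x|_I\in\B).\]
\end{enumerate}
\end{proposition}
\begin{proof}
For TASEP, (i) and (ii) are Lemma \ref{l:bhk} with $\eta_1=\eta_2$ and barriers that are infinite outside the relevant sets. Let $g$ be infinite outside $J$, and take $\eta_1=\eta$, $g_1=g+u$, $\eta_2=\eta+u$, $g_2=g$, with $u>0$ even. This gives the discrete form of $F_J(g+u)F_J(g-u)\le F_J(g)^2$.

To pass to the limit, raise all barriers and the thresholds $u_i$ by $\delta>0$. Apply the portmanteau theorem with strict inequalities on the left and weak ones on the right, and let $\delta\downarrow0$. This proves (i) and (ii). It also proves (iii), since a monotone midpoint concave function is concave.

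For (iv), take $x_1=x$ in Section \ref{s:tasep}, and let $\eta^x\le\eta$ be the initial state built from the wedge at $x$ alone. For a lattice path $f$ on $I$, apply Lemma \ref{l:bhk} with $\eta_1=\eta^x$, $\eta_2=\eta$, both barriers equal to $f$ on $I$, and $U=\{\,\cdot\ge f\text{ on }I\}$. We get
\[\P_{\eta^x}(\xi_t|_I=f)\,\P_\eta(\xi_t\le f\text{ on }I)\le\P_\eta(\xi_t|_I=f).\]
Sum this against a bounded continuous nonnegative function that vanishes outside $\{f>M\}$, and take the limit.
\end{proof}

The next proposition exchanges a piece of $h$ with a piece of an independent Brownian path. Let $J\subset J'\subset W=[A,B]$ be compact intervals, with $J$ in the interior of $J'$. For $\xi,\zeta\in\C(W)$, say that $\zeta$ {\bf crosses} $\xi$ for $(J,J')$ if $\zeta<\xi$ on $J$, and $\zeta>\xi$ somewhere in each of the two components of $J'\setminus J$. Write $\partial\xi=(\xi(A),\xi(B))$.

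\begin{proposition}\label{p:switch}
For every Borel function $\Phi\ge0$ on $\R^2\times\R^2\times\C(J)\times\C(J)$,
\begin{multline*}
\E\int \1(\zeta\text{ crosses }h)\,F_{J'}(\zeta)\,\Phi(\partial h,\partial\zeta,h|_J,\zeta|_J)\,\W_W(d\zeta)\\
\le\E\int F_J(\zeta)\,\Phi(\partial h,\partial\zeta,\zeta|_J,h|_J)\,\W_W(d\zeta).
\end{multline*}
\end{proposition}
\begin{proof}
Consider TASEP first, with the intervals rounded outward to the lattice and with counting measure in place of $\W_W$. Suppose that $\zeta$ crosses $\xi$. By parity, the two paths meet on both sides of $J$. Let $\hat J\subset J'$ be the smallest interval containing $J$ at whose endpoints they agree. Exchange $\xi$ and $\zeta$ on $\hat J$ to get $(\xi',\zeta')$. This map is injective, since $\hat J$ can be read off from the new pair, and it does not change the values at $A$ and $B$. Lemma \ref{l:mono} on $\hat J$ gives
\[\P_\eta(\xi_t|_W=\xi)\,\P_\eta(\xi_t\le\zeta\text{ on }J')\le\P_\eta(\xi_t|_W=\xi')\,\P_\eta(\xi_t\le\zeta'\text{ on }J).\]
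Multiply by $\Phi(\partial\xi,\partial\zeta,\xi|_J,\zeta|_J)=\Phi(\partial\xi',\partial\zeta',\zeta'|_J,\xi'|_J)$ and sum. This proves the discrete inequality.

Now let $\Phi$ be bounded and continuous, and zero when $|\partial\zeta|$ is large. Write $F_{J'}$ and $F_J$ as probabilities for an independent copy $\tilde h$ of $h$. Crossing is an open condition. Also $\max_{J'}(\tilde h-\zeta)\ne0$ almost everywhere, because $\W_W$ is invariant under adding constants, and likewise for $J$. So the inequality survives the limit \eqref{e:scale}. It is an inequality between two measures that are finite where $\partial\zeta$ is bounded, so it extends to all Borel $\Phi\ge0$.
\end{proof}

\section{An upper bound on the density}\label{s:dens}

All our upper bounds come from the following estimate, with different choices of the curve $\gamma$. Let $L_1,L_2\ge1$, and set $A=a-L_1$, $B=b+L_2$ and $W=[A,B]$. Let $\gamma$ be a Lipschitz function on $W$ that is linear on $[A,a]$ and on $[b,B]$, with
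\[d_1=\gamma(A)-\gamma(a)\ge0,\qquad d_2=\gamma(B)-\gamma(b)\ge0.\]
Put $H_1=(h(A)-\gamma(A))_+$ and $H_2=(h(B)-\gamma(B))_+$. For $f\in\C(I)$ put
\[K_1=f(a)-\gamma(a),\qquad K_2=f(b)-\gamma(b),\qquad \lambda_i=2+\frac{K_i}{2L_i}.\]

\begin{proposition}\label{p:dens}
Suppose that $F_W(\gamma-r)\ge\exp(-|W|nr^3)$ for some $n,r\ge1$, and let $w\in[\gamma(a)+1,\infty]$. On the set $\{f\ge\gamma+1\}$, the law of $h|_I$ has a density $D$ with respect to $\W_I$, and almost everywhere on this set
\begin{multline*}
D(f)\le F_I(f)\;\E\big[e^{\lambda_1H_1+\lambda_2H_2}\,\big|\,h(a)\le w\big]\\
\times\exp\bigg\{\frac14\int_I\gamma'^2+\sum_{i=1}^2\Big(\lambda_i(d_i+3)-\frac{K_i^2}{4L_i}\Big)+C|W|(nr^2)^{2/3}\bigg\}.
\end{multline*}
Here $C$ is an absolute constant.
\end{proposition}
\begin{proof}
Set $\Lambda=|W|nr^3$ and $\delta=\frac12(nr^2)^{-1/3}$. Let $N_i=\lceil H_i\rceil$. Fix integers $k_1,k_2\ge0$ and a Borel set $\B\subset\{f\ge\gamma+1\}$. Define the events
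\[E=\{h|_I\in\B,\ N_1=k_1,\ N_2=k_2\},\qquad U=\{N_1\ge k_1,\ N_2\ge k_2\}.\]
Let $g$ equal $\gamma$ on $I$ and be linear on $[A,a]$ and $[b,B]$, with $g(A)=\gamma(A)+k_1+1$ and $g(B)=\gamma(B)+k_2+1$. Then $F_W(g-r)\ge e^{-\Lambda}$. On $E$, the path $h$ is at least $g+1$ on $I$ and at most $g-1$ at $A$ and $B$.

\medskip\noindent\textbf{Step 1.} We choose a grid for the crossing points. By Proposition \ref{p:corr}(iii), $\max_J(h-g)$ has no atom at $0$ for $I\subset J\subset W$. Hence $y\mapsto F_{[a,y]}(g)$ is continuous and nonincreasing on $[b,B]$, with values in $[e^{-\Lambda},1]$. So there are points $b=b_0<b_1<\cdots$, ending at $B$ after at most $\Lambda+1$ steps, with $F_{[a,b_{j+1}]}(g)\ge e^{-1}F_{[a,b_j]}(g)$. Choose $a=a_0>a_1>\cdots$, ending at $A$, in the same way using $F_{[y,b]}(g)$.

Let $J=[a_i,b_j]$ and $J'=[a_{i+1},b_{j+1}]$. Two applications of Proposition \ref{p:corr}(ii) give $F_{J'}(g)\ge e^{-2}F_J(g)$. The functions $\log F_J(g+u)$ and $\log F_{J'}(g+u)$ are concave in $u$, with values in $[-\Lambda,0]$ for $u\ge-r$. So their slopes are at most $2\Lambda/r$ for $u\ge-\delta$. Therefore
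\begin{equation}\label{e:ratio}
F_J(g+\delta)\le e^{2+4\delta\Lambda/r}F_{J'}(g-\delta).
\end{equation}

\medskip\noindent\textbf{Step 2.} Let $\mathcal T=\{\zeta:|\zeta-g|<\delta\text{ on }W\}$. If $E$ holds and $\zeta\in\mathcal T$, then $\zeta<h$ on $I$ and $\zeta>h$ at $A$ and $B$. Almost everywhere, the maximum of $\zeta-h$ over each grid cell is nonzero. So $\zeta$ crosses $h$ for one of the at most $(\Lambda+1)^2$ pairs $(J,J')$ from Step 1.

For each pair, apply Proposition \ref{p:switch} with $\Phi(\partial h,\partial\zeta,f_1,f_2)$ the indicator that $U$ holds, that $\zeta$ is within $\delta$ of $g$ at $A$ and $B$, that $f_1|_I\in\B$, and that $f_2\le g+\delta$ on $J$. We get
\begin{multline*}
F_{J'}(g-\delta)\;(\P\otimes\W_W)(E,\ \zeta\in\mathcal T,\ \zeta\text{ crosses }h)\\
\le\P(U,\ h\le g+\delta\text{ on }J)\int_\B F_I(f)\,q_1q_2\,\W_I(df).
\end{multline*}
Here $q_i$ is the probability that a centered Gaussian of variance $2L_i$ is within $\delta$ of $\hat d_i-K_i$, where $\hat d_i=d_i+k_i+1$. By Proposition \ref{p:corr}(i), the probability on the right is at most $F_J(g+\delta)\P(U\mid h(a)\le w)$. Using \eqref{e:ratio} and summing over the pairs,
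\begin{equation}\label{e:step2}
\P(E)\,\W_W(\mathcal T)\le(\Lambda+1)^2e^{2+4\delta\Lambda/r}\,\P(U\mid h(a)\le w)\int_\B F_I(f)\,q_1q_2\,\W_I(df).
\end{equation}

\medskip\noindent\textbf{Step 3.} The Cameron--Martin formula, Jensen's inequality on the symmetric set $\{|\zeta|<\delta\}$, and the Brownian small ball estimate give
\[\W_W(\mathcal T)\ge\exp\Big(-\frac14\int_I\gamma'^2-\frac{\hat d_1^2}{4L_1}-\frac{\hat d_2^2}{4L_2}-\frac{C|W|}{\delta^2}\Big).\]
Since $\delta\le1/2$ and $L_i\ge1$,
\[e^{\hat d_i^2/(4L_i)}q_i\le\exp\frac{\hat d_i^2-(\hat d_i-K_i)^2+\hat d_i+K_i}{4L_i}\le\exp\Big((\lambda_i-1)(d_i+k_i+2)-\frac{K_i^2}{4L_i}\Big).\]
By the choice of $\delta$, the remaining factors $(\Lambda+1)^2e^{2+4\delta\Lambda/r}e^{C|W|/\delta^2}$ are at most $\exp(C|W|(nr^2)^{2/3})$. Insert these bounds into \eqref{e:step2} and sum over $k_1$ and $k_2$. The proposition follows from
\[\sum_{k=0}^{N_i}e^{(\lambda_i-1)k}\le e^{\lambda_iN_i}\le e^{\lambda_i(H_i+1)}.\qedhere\]
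\end{proof}

Below we apply this proposition with parameters that depend on $f$. They always come from a countable family, so the exceptional null sets cause no difficulty.

\section{Proof of Theorem \ref{t:bdd}(i)}\label{s:bdd}

After a translation and a vertical shift, we may assume that $a=0$ and that $h_0(x)\le\alpha x^2$ for some $\alpha\in[0,3/4)$. Put $\alpha'=\alpha/(1-\alpha)<3$. Completing the square,
\begin{equation}\label{e:square}
h_0(x)+\cS(x,y)-\alpha'y^2\le\cR(x,y)-\frac14\Big(x-\frac{y}{1-\alpha}\Big)^2 .
\end{equation}
By Lemma \ref{l:box} and a union bound, uniformly in $y$,
\begin{equation}\label{e:crude}
\P(h(y)-\alpha'y^2>r)\le Ce^{-r^{3/2}},\qquad r\ge0.
\end{equation}
Fix $w\ge0$ with $\P(h(0)\le w)\ge1/2$. We need two estimates.

\begin{lemma}\label{l:low}
For $r\ge1$ and $|W|\ge1$ we have $\P(h(y)\le\alpha'y^2-r\text{ on }W)\ge\exp(-C|W|r^{7/2})$.
\end{lemma}
\begin{proof}
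Cover $\R\times W$ by unit squares, and ask that the right side of \eqref{e:square} be at most $-r$ on each. For each unit interval of values of $y$, there are $O(\sqrt r)$ squares with $|x-y/(1-\alpha)|\le 4\sqrt r+C$ somewhere. By Lemma \ref{l:box}, each of them satisfies the requirement with probability at least $e^{-Cr^3}$. For the other squares, the product of the probabilities is bounded below by a constant, by the upper tail bound in the same lemma. Now use (S3).
\end{proof}

The second estimate says that when $h(0)$ is low, upper deviations to the left and to the right of $0$ must be paid for separately.

\begin{lemma}\label{l:three}
Fix $M_0\ge1$ and $\e>0$. There is a constant $C$ such that the following holds. Let $\lambda_1,\lambda_2\ge0$ with $\lambda=\lambda_1+\lambda_2\ge1$, and let $-M_0\lambda\le A<0<B\le M_0\lambda$. Put $H_1=(h(A)-\alpha'A^2)_+$ and $H_2=(h(B)-\alpha'B^2)_+$. Then
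\[\E\big[e^{\lambda_1H_1+\lambda_2H_2};\ h(0)\le w\big]\le C\exp\Big(\frac{\lambda_1^3+\lambda_2^3}{12}+\e\lambda^3\Big).\]
\end{lemma}
\begin{proof}
By \eqref{e:crude}, $\E e^{2\lambda_1H_1+2\lambda_2H_2}\le Ce^{C\lambda^3}$, so we may assume that $\lambda$ is large. For $M\ge8M_0$, let $G$ be the event that the right side of \eqref{e:square} is nonpositive for $|x|>M\lambda$ and $y\in\{A,B\}$. Lemma \ref{l:box} gives $\P(G^c)\le Ce^{-cM^3\lambda^3}$. By the Cauchy--Schwarz inequality, we can fix $M$ so large that $G^c$ contributes at most a constant to the expectation.

Define the continuous functionals
\[\Psi_\pm(e)=\max_{|x|\le M,\ 0\le\pm y\le M}\Big(\min\big\{e(x,0;y,1)+\alpha x^2-\alpha'y^2,\ e(x,0;y,1)-e(x,0;0,1)\big\}\Big)_+ .\]
If $h(0)\le w$, then $h_0(x)\le\min\{\alpha x^2,\,w-\cS(x,0)\}$ for all $x$. So on $G\cap\{h(0)\le w\}$,
\begin{equation}\label{e:HPsi}
H_1\le w+\lambda^2\Psi_-(\cL^\lambda),\qquad H_2\le w+\lambda^2\Psi_+(\cL^\lambda).
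\end{equation}
We claim that
\begin{equation}\label{e:rate}
\mathcal I(e)\ge\tfrac43\big(\Psi_-(e)^{3/2}+\Psi_+(e)^{3/2}\big).
\end{equation}
Let $e$ be as in \eqref{e:planted}. Let $m_+$ be the integral of $\sqrt\rho\,d\nu$ over the open half-plane of positive positions, and define $m_-$ likewise. By H\"older's inequality in time, the part of the graph of a path $\pi:[0,1]\to\R$ where $\pi>0$ has $\nu$-measure at most $m_+^{2/3}$.

Take a path $\pi$ from $(x,0)$ to $(y,1)$ with $y>0$, and call the expression under the supremum in \eqref{e:planted} its weight. If $\pi$ stays positive, its weight is at most
\[m_+^{2/3}-(x-y)^2\le m_+^{2/3}+\alpha'y^2-\alpha x^2.\]
Otherwise, compare $\pi$ with the path that follows it until its last zero and then stays at $0$. This shows that the weight of $\pi$ is at most $e(x,0;0,1)+m_+^{2/3}$. Taking the supremum over $\pi$ gives $\Psi_+(e)\le m_+^{2/3}$. In the same way $\Psi_-(e)\le m_-^{2/3}$, and \eqref{e:rate} follows.

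Both $\lambda^2\Psi_\pm(\cL^\lambda)$ are at most the maximum of $\cR_+$ on $[-M\lambda,M\lambda]^2$. So Lemma \ref{l:box} supplies the moment condition in Varadhan's lemma \cite[Theorem 4.3.1]{DZ}. Since $\sup_{u\ge0}(\tau u-\frac43u^{3/2})=\tau^3/12$, for fixed $\tau_1,\tau_2\ge0$ we get
\[\limsup_{\lambda\to\infty}\lambda^{-3}\log\E\exp\big(\lambda^3(\tau_1\Psi_-+\tau_2\Psi_+)(\cL^\lambda)\big)\le\frac{\tau_1^3+\tau_2^3}{12}.\]
The expectation is monotone in $\tau_1$ and $\tau_2$, so this bound holds uniformly over $[0,1]^2$. Take $\tau_i=\lambda_i/\lambda$ and use \eqref{e:HPsi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bdd}(i)]
Given $f\in\C(I)$, let $m$ be the least positive integer with $f\ge1-m$. Choose $x_0$ with $h_0(x_0)>-\infty$. Then $h\ge h_0(x_0)+\cS(x_0,\cdot)$, so (S4) at a point where $f$ is minimal gives
\[F_I(f)\le Ce^{-cm^3}.\]
We apply Proposition \ref{p:dens} with $\gamma=-m$ on $I$, so that $K_1=f(a)+m$ and $K_2=f(b)+m$. Put $K=K_1+K_2$ and choose
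\[\theta=12^{-1/2},\qquad L_i=\big\lceil\theta\sqrt{K_i}\,\big\rceil,\qquad\gamma(A)=\alpha'A^2,\qquad\gamma(B)=\alpha'B^2.\]
By convexity, $\gamma(y)\ge\alpha'y^2-r$ on $W$ with $r=m+3\ell^2$. By Lemma \ref{l:low} we may take $n=C\sqrt r$, and then $|W|(nr^2)^{2/3}=O(m^{5/3}\sqrt K)$. We also have
\[\lambda_i=\frac{\sqrt{K_i}}{2\theta}+O(1),\qquad d_i=\alpha'\theta^2K_i+m+O(\sqrt{K_i}),\qquad\frac{K_i^2}{4L_i}=\frac{K_i^{3/2}}{4\theta}+O(K_i).\]
Lemma \ref{l:three} applies, since $|A|,B\le C(\lambda_1+\lambda_2)$. The leading coefficient of $K_i^{3/2}$ in $\lambda_id_i-K_i^2/(4L_i)+\lambda_i^3/12$ is
\[\frac{\alpha'\theta}{2}-\frac1{4\theta}+\frac1{96\theta^3}=-\frac{3-\alpha'}{24\theta}<0.\]
For any $\e>0$ we therefore get
\[\log D(f)\le-cm^3-\frac{3-\alpha'}{24\theta}\big(K_1^{3/2}+K_2^{3/2}\big)+\e K^{3/2}+C_\e\big(K+m^{5/3}\sqrt K\big).\]
By Young's inequality, $K+m^{5/3}\sqrt K=o(K^{3/2}+m^3)$ as $K+m\to\infty$. Taking $\e$ small,
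\[D(f)\le C\exp\big(-c(m^3+K^{3/2})\big).\]
Finally, $K\ge V(f)$ and $K+m\ge|\min f|$. So $D(f)\le C\exp(-cV(f)^{3/2}-c|\min f|^{3/2})$, and \eqref{e:XD} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:lp} below the critical exponent}\label{s:lp}

We first treat compactly supported initial conditions. The bound has the same exponential order as the $L^p$ norm of the density of a Brownian motion with drift $2R$.

\begin{proposition}\label{p:compact}
Fix $I$, $p>1$ and $\e>0$. There is a constant $C$ such that for every $R\ge0$ and every finitary $h_0$ equal to $-\infty$ outside $[-R,R]$,
\[\|X\|_{L^p(\mu)}\le C\exp\big((1+\e)(p-1)\ell R^2\big).\]
\end{proposition}
\begin{proof}
By enlarging $R$ and $C$, we may assume that $R$ exceeds any given constant.

\medskip\noindent\textbf{Step 1.} We specialize Proposition \ref{p:dens}. The function $\psi(y)=\sup_x(2xy-\phi(x))$ is convex and $2R$-Lipschitz. We have
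\begin{equation}\label{e:psi}
h(y)\le\psi(y)+\max_{|x|\le R}\cR(x,y),\qquad \P(h(y)\le\psi(y)-u)\le Ce^{-cu^3}.
\end{equation}
The second bound holds for $y\in I$ and $u\ge0$, by (S4) at a point $x$ that nearly attains $\psi(y)$.

Let $\gamma$ be Lipschitz on $I$ with $\gamma\ge\psi-r$, where $r\ge1$. Take $L_1=L_2=L$, and extend $\gamma$ with slope $-2R$ on the left and $2R$ on the right. Then $d_i=2RL$ and $\gamma\ge\psi-r$ on $W$. Put $\lambda=\max(\lambda_1,\lambda_2)$. By \eqref{e:psi}, Lemma \ref{l:box} and (S3),
\[F_W(\gamma-r)\ge e^{-CR|W|r^3},\qquad \E e^{\lambda_1H_1+\lambda_2H_2}\le CRe^{2\lambda r+C\lambda^3}.\]
Proposition \ref{p:dens} with $w=\infty$ gives, for almost every $f\ge\gamma+1$,
\begin{equation}\label{e:Dcomp}
D(f)\le F_I(f)\exp\bigg\{\frac14\int_I\gamma'^2+\sum_{i=1}^2\Big(RK_i-\frac{K_i^2}{4L}\Big)+C\big(RL+\lambda r+\lambda^3+LR^{2/3}r^{4/3}\big)\bigg\}.
\end{equation}

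\medskip\noindent\textbf{Step 2.} We bound $X$ pointwise. Define
\[\cE_R(f)=\sup_\sigma\Big(\int_I\sigma\,df-\int_I\sigma^2\,dy\Big)\ge0,\]
where $\sigma:I\to[-R,R]$ is nondecreasing and the first integral is defined by integration by parts. Let $g$ be the largest convex $2R$-Lipschitz function below $f$. Take $\sigma=g'/2$ inside $I$, with $\sigma(a)=-R$ and $\sigma(b)=R$. By the maximality of $g$, the measure $d\sigma$, including any atoms at $a$ and $b$, is carried by $\{f=g\}$. Integrating $\int\sigma\,d(f-g)$ by parts, we find
\begin{equation}\label{e:dual}
\frac14\int_Ig'^2+R\,(f-g)(a)+R\,(f-g)(b)\le\cE_R(f).
\end{equation}
Put $K=R+\max f-\min f$ and $v=\min_I(f-\psi)$. Note that $g\ge\psi+v$ and $g\ge\min f$.

Suppose that $v\le K^3$. From a countable dense subset of the Lipschitz functions in $H^1(I)$, choose $\gamma$ with $g-3\le\gamma\le g-1$ and $\int\gamma'^2\le\int g'^2+1$. Take $r=3+\lceil v_-\rceil$ and $L=\lceil K^{2/5}\rceil$. Then $\lambda\le CK^{3/5}$, and $F_I(f)\le Ce^{-cr^3}$ by \eqref{e:psi}. The last term in the exponent of \eqref{e:Dcomp} is at most
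\[C\big(K^{9/5}+K^{16/15}r^{4/3}\big)\le\frac c2r^3+CK^{48/25}.\]
With \eqref{e:dual}, this gives $D(f)\le\exp(\cE_R(f)+CK^{48/25}-cv_-^3)$.

Suppose instead that $v>K^3$. Take $\gamma=\psi$, $r=1$ and $L=\lceil v^{3/5}\rceil$. Then $v\le K_i\le Cv$ and $R\le v^{1/3}$, and \eqref{e:Dcomp} gives $D(f)\le\exp(Cv^{4/3}-cv^{7/5})$.

Adding a constant to $f$ shifts $v$ and changes neither $K$ nor $\cE_R(f)$. So by \eqref{e:XD}, for $\mu$-a.e.\ $f$,
\begin{equation}\label{e:Xcomp}
X(f)\le\exp\big(\cE_R(f)+C(R+\|f\|_\infty)^{48/25}\big).
\end{equation}

\medskip\noindent\textbf{Step 3.} We have $\cE_R(f)=R^2\cE_1(f/R)$, and $\cE_1$ is Lipschitz in the uniform norm. For $q>1$, Schilder's theorem and Varadhan's lemma \cite{DZ} give
\[\lim_{R\to\infty}R^{-2}\log\int e^{q\cE_R}\,d\mu=\sup_{f,\sigma}\int_I\Big(q\sigma f'-q\sigma^2-\frac{f'^2}4\Big)\le q(q-1)\ell,\]
where $|\sigma|\le1$. Every $L^{q}(\mu)$ norm of $\exp(C(R+\|f\|_\infty)^{48/25})$ with $q<\infty$ is $e^{o(R^2)}$. Apply H\"older's inequality to \eqref{e:Xcomp} with $q$ slightly larger than $p$.
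\end{proof}

For general $h_0$, we run the process until shortly before time $1$ and then restrict it to a random compact set.

\begin{proof}[Proof of Theorem \ref{t:lp} for $p<p_c$]
Choose $p<p'<q<p_c$, a finite $\kappa_1<\kappa$, and $\e>0$, such that
\begin{equation}\label{e:choice}
(1+\e)^2(q-1)\ell<\tfrac43\kappa_1^{3/2}.
\end{equation}
It is enough to prove that for all Borel $\B\subset\C_0(I)$,
\begin{equation}\label{e:weak}
\P(h-h(a)\in\B)\le C\mu(\B)^{1-1/p'}.
\end{equation}
Indeed, taking $\B=\{X>u\}$ then gives $\mu(X>u)\le Cu^{-p'}$. We may assume that $\mu(\B)=e^{-K^2}$ with $K\in[0,\infty)$.

Let $\eta>0$ and $s\in(0,1/2)$ be small constants, to be chosen. Let $\cR_1$ and $\cR_2$ be the independent copies of $\cR$ obtained by rescaling $\cL$ on the time intervals $[0,1-s]$ and $[1-s,1]$. Put
\[Z_i=\sup_{x,y}\big(\cR_i(x,y)-|x|-|y|\big)_+,\qquad Y=-\min_Ih.\]
By Lemma \ref{l:box}, $\P(Z_i>r)\le e^{-(4/3-o(1))r^{3/2}}$ and $\P(Y>r)\le Ce^{-cr^2}$. For $y\in I$ and $x,z\in\R$,
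\begin{align*}
h_0(x)&+\cL(x,0;sz,1-s)+\cL(sz,1-s;y,1)\\
&\le Z_1+s^{1/3}Z_2-\phi(x)-\frac{s}{1-s}(x-z)^2+C_s(1+|x|+|z|)\\
&\le Z_1+s^{1/3}Z_2-\kappa_1|z|^{4/3}+C_s' .
\end{align*}
The last step uses $\kappa_1<\kappa$, treating separately the case where $|x-z|$ is at most a small multiple of $|z|$. Define $R$ and the event $G$ by
\[\kappa_1R^{4/3}=Z_1+\eta K^{4/3},\qquad G=\big\{s^{1/3}Z_2+Y+C_s'<\eta K^{4/3}\big\}.\]
On $G$, points with $|z|>R$ do not contribute to $h(y)$ for $y\in I$. By the metric composition law, $h$ then agrees on $I$ with
\[\tilde h(y)=\max_{|x|\le sR}\big(h_{1-s}(x)+\cL(x,1-s;y,1)\big).\]
Given $\eta$, choose $s$ so small that $\P(G^c)\le Ce^{-K^2}$ for all $K$.

Both $R$ and $h_{1-s}$ are determined by the landscape up to time $1-s$. Condition on them and apply Proposition \ref{p:compact}. After rescaling the remaining time to $1$, the interval has length $s^{-2/3}\ell$ and the support has radius $s^{1/3}R$, so $\ell R^2$ is unchanged. By H\"older's inequality,
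\[\P(h-h(a)\in\B)\le Ce^{-K^2}+C\,\E\big[e^{(1+\e)(q-1)\ell R^2}\big]\,\mu(\B)^{1-1/q}.\]
Now $\kappa_1^{3/2}R^2\le(1+\e)Z_1^{3/2}+C_\e\eta^{3/2}K^2$. By \eqref{e:choice}, the expectation is at most $C\exp(C'\eta^{3/2}K^2)$, where $C'$ does not depend on $\eta$ or $s$. Choosing $\eta$ with $C'\eta^{3/2}<1/p'-1/q$ gives \eqref{e:weak}.
\end{proof}

\section{Lower bounds and fast growing initial conditions}\label{s:lower}

We begin with the narrow wedge. The next lemma is a version of the lower bound in \cite{Dau} that keeps track of the height as well as the increments.

\begin{lemma}\label{l:wedge}
There are constants $M,C$, depending only on $I$, such that the density of $\A_1|_I$ with respect to $\W_I$ is at least
\[\exp\Big(-\tfrac23f(a)^{3/2}-\tfrac23f(b)^{3/2}-Cf(a)-Cf(b)\Big)\]
at almost every $f>M$.
\end{lemma}
\begin{proof}
Choose $M\ge1$ so that $G=\{|\A_1|\le M\text{ on }I\}$ has probability at least $1/2$. Put $L_1=\lceil\sqrt{f(a)}\,\rceil$, $L_2=\lceil\sqrt{f(b)}\,\rceil$, $A=a-L_1$ and $B=b+L_2$. Let $\mathcal F$ be generated by the lower curves and by $\A_1$ outside $(A,B)$.

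Let $\nu_-^z$ be the law of a Brownian bridge from $(A,\A_1(A))$ to $(a,z)$, multiplied by the heat kernel between these points and restricted to paths above $\A_2$. Let $Z_-(z)$ be its total mass. Define $\nu_+^z$ and $Z_+(z)$ on $[b,B]$ in the same way, and let $Z$ be the corresponding mass for the whole of $[A,B]$. By the Brownian Gibbs property, the density of $\A_1|_I$ given $\mathcal F$ is
\[D_{\mathcal F}(f)=Z^{-1}Z_-(f(a))\,Z_+(f(b))\,\1(f>\A_2\text{ on }I).\]

Let $|z|\le M$, and set $\chi(y)=\tau(y-A)^2$ with $\tau=(f(a)-z)/L_1^2\ge0$. Adding $\chi$ to a path that ends at $z$ makes it end at $f(a)$ and keeps it above $\A_2$. By the Cameron--Martin formula,
\[Z_-(f(a))\ge\int e^{-\Theta_-(\omega)}\,\nu_-^z(d\omega),\qquad\Theta_-(\omega)=\frac12\int_A^a\chi'\,d\omega+\frac14\int_A^a\chi'^2 .\]
The same holds on the right, with a functional $\Theta_+$.

Use these bounds with $z=g(a)$ and $z=g(b)$, and integrate against $\W_I$ over all $g$ with $|g|\le M$ and $g>\A_2$. This set has measure at most $2M$, and if it is nonempty then $f>\A_2$ on $I$. We obtain
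\[2M\,D_{\mathcal F}(f)\ge\E\big[e^{-\Theta_-(\A_1)-\Theta_+(\A_1)}\1_G\,\big|\,\mathcal F\big].\]
Write $\A_1(y)=\cR(0,y)-y^2$. On $G$ we have $\tau=1+O(1/L_1)$, and
\[\Theta_-(\A_1)=\frac{\tau+\tau^2}{3}L_1^3-\tau aL_1^2+\tau\Big(L_1\cR(0,a)-\int_A^a\cR(0,y)\,dy\Big).\]
By stationarity, $\E[\Theta_-(\A_1)\mid G]\le\frac23f(a)^{3/2}+Cf(a)$, and similarly for $\Theta_+$. Take expectations and apply Jensen's inequality conditionally on $G$.
\end{proof}

Let $h_0$ be finitary and suppose that $\phi(x)<\infty$. By (S1), the process $h^x(y)=h_0(x)+\cS(x,y)$ has the law of $\A_1(y)+2xy-\phi(x)$. For $f\in\C(I)$ put
\[f^x(y)=f(y)+\phi(x)-2xy.\]
Combine Lemma \ref{l:wedge}, the Cameron--Martin formula and Proposition \ref{p:corr}(iv). We find constants $M,C$, not depending on $x$, such that on the set $\{f>M,\ f^x>M\}$ the law of $h|_I$ dominates the measure with $\W_I$-density
\begin{equation}\label{e:lower}
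\exp\bigg\{x\big(f(b)-f(a)\big)-\ell x^2-\sum_{y\in\{a,b\}}\Big(\tfrac23f^x(y)^{3/2}+Cf^x(y)\Big)\bigg\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:bdd}(iii)]
Fix one $x$ with $\phi(x)<\infty$. Given $f\in\C_0(I)$, integrate \eqref{e:lower} over the shifts $f+u$ whose minimum lies in $[M',M'+1]$, where $M'$ is a large constant. For these shifts, $(f+u)^x$ is at most $V(f)+C$ at $a$ and $b$. Also $|f(b)-f(a)|\le V(f)$. The bound follows.
\end{proof}

For the two remaining statements we let $|x|\to\infty$ along a sequence on which $\phi$ is finite. By reflection we may assume that $x\to+\infty$. For $K\ge1$ put
\[\B_K=\{f\in\C_0(I):\ f\ge-1,\ K\le f(b)\le K+1\}.\]
The reflection principle gives $\mu(\B_K)=\exp(-K^2/(4\ell)+O(K))$. Since $h_0$ is finitary, $\phi(x)/x\to\infty$. So for large $x$, the bound \eqref{e:lower} applies to $f+u$ for all $f\in\B_K$ and $u\in[M+2,M+3]$. Writing $\phi=\phi(x)$, we get for $\mu$-a.e.\ $f\in\B_K$
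\begin{equation}\label{e:final}
\log X(f)\ge xK-\ell x^2-\tfrac23\phi^{3/2}-\tfrac23(\phi+K)^{3/2}-C\big(x\sqrt{\phi+K}+\phi+K\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:bdd}(ii)]
Choose the sequence so that $\phi=(1-\beta+o(1))x^2$, and take $K=x^2-\phi$. The right side of \eqref{e:final} is
\[\Big(\beta-\tfrac23(1-\beta)^{3/2}-\tfrac23+o(1)\Big)x^3.\]
The coefficient is strictly increasing in $\beta$ and vanishes at $\beta=3/4$. So for $\beta>3/4$, the density is arbitrarily large on sets of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lp} for $p>p_c$]
Here $\kappa<\infty$, and we may assume that $p<\infty$. Choose the sequence so that $\phi=(\kappa+o(1))x^{4/3}$, and take $K=2p\ell x$. By \eqref{e:final}, almost everywhere on $\B_K$,
\[\log X\ge\Big((2p-1)\ell-\tfrac43\kappa^{3/2}-o(1)\Big)x^2.\]
Since $\log\mu(\B_K)=-(p^2\ell+o(1))x^2$, we conclude that
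\[\log\int X^p\,d\mu\ge p\Big((p-1)\ell-\tfrac43\kappa^{3/2}-o(1)\Big)x^2 .\]
For $p>p_c$ the right side tends to infinity.
\end{proof}

\end{document}
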